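\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\psd}{p_{\rm sd}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\comments}{\bigbreak\noindent\textbf{Remarks and comments.}}
\newcommand{\cm}[1]{\medbreak\noindent\textbf{#1.}}
\numberwithin{equation}{section}

\title{The self-dual point of the plaquette random-cluster model is critical in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the critical point of the random-cluster model on the $k$-cells of $\Z^{2k}$, for every $q>1$ and all large $k$. The probability that a rectangle's boundary is spanned by an open surface obeys an area law below $\sqrt q/(1+\sqrt q)$ and a perimeter law above it, and the transition is of first order. In particular, Wegner's self-dual Ising gauge theories have a sharp deconfinement transition at their self-dual point in all high even dimensions. The proof is a Peierls argument in which the energy of a contour is the excess rank of a boundary operator.
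\end{abstract}

\section{Introduction}

Duality maps the edges of $\Z^2$ to edges, and more generally the $k$-cells of $\Z^{2k}$ to $k$-cells. Wegner \cite{Weg} used this to construct a self-dual Ising model in each even dimension. The corresponding percolation model is the plaquette random-cluster model of Hiraoka and Shirai \cite{HS}, which we now define.

Let $d=2k$, let $E$ be the set of $k$-cells of the cubical complex $\Z^d$, and let $\partial$ be the boundary operator with coefficients in a field $\F$. For $T\subset E$, let $\langle T\rangle$ be the linear span of $\{\partial e:e\in T\}$. We say that $T$ \emph{spans} $e$ if $\partial e\in\langle T\setminus\{e\}\rangle$. For finite $T$, set $r(T):=\dim\langle T\rangle$. Given $p\in(0,1)$, $q\ge1$ and a finite $\Lambda\subset E$, the set $\omega\subset\Lambda$ of \emph{open} cells has law
$$\phi^0_{\Lambda,p}(\omega)\ \propto\ p^{|\omega|}(1-p)^{|\Lambda\setminus\omega|}q^{-r(\omega)} .$$
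The \emph{free measure} $\phi^0_p$ is the limit as $\Lambda\uparrow E$. The \emph{wired measure} $\phi_p^1$ is recalled in Section~\ref{sec:main}. For $k=1$ these are the usual planar random-cluster measures.

Let $\Sigma$ be a $k$-dimensional lattice rectangle and $\gamma=\partial\Sigma$. Write ${\rm Area}(\gamma)$ and ${\rm Per}(\gamma)$ for the numbers of cells of $\Sigma$ and of $\gamma$, and let $V_\gamma$ be the event that $\gamma\in\langle\omega\rangle$. Set $\psd:=\sqrt q/(1+\sqrt q)$.

\begin{theorem}\label{thm:main}
For every $q_0>1$ there exists $k_0$ such that the following holds for all $k\ge k_0$, all $q\ge q_0$ and every field $\F$.
\begin{enumerate}
\item If $p\le\psd$, there is $c>0$ such that $\phi^0_p[V_\gamma]\le\exp(-c\,{\rm Area}(\gamma))$ whenever all the sides of $\Sigma$ are large enough.
\item If $p>\psd$, there is $C<\infty$ such that $\phi^0_p[V_\gamma]\ge\exp(-C\,{\rm Per}(\gamma))$ for every $\Sigma$.
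\item The transition is of first order: $\phi^0_{\psd}[e\in\omega]<\frac12<\phi^1_{\psd}[e\in\omega]$.
\end{enumerate}
\end{theorem}

When $q$ is prime, $\F=\F_q$ and $p=1-e^{-\beta}$, the quantity $\phi^0_p[V_\gamma]$ is the Wilson loop expectation of the $q$-state Potts gauge theory with spins on $(k-1)$-cells \cite{DS1}. Hence there is one $k_0$ such that, for $k\ge k_0$, all these theories pass from an area law to a perimeter law at $\beta=\log(1+\sqrt q)$. Wegner's model is the case $q=2$.

For $k=1$, the critical point was computed in \cite{BD}, and again in \cite{DRT}. Transitions from an area law to a perimeter law were established for cells of codimension one in \cite{ACCFR,DS2}, where the dual model lives on edges. For $k\ge2$, Duncan and Schweinhart \cite[Section~1.1]{DS1} conjectured that such a transition occurs at $\psd$. Extending \cite{DKS}, they proved that giant cycles appear on the torus at $\psd$ when ${\rm char}\,\F\ne2$. The transition itself was known for very large $q$ on $\Z^4$ \cite{KS,LMR}. To our knowledge, it was not known for the Ising case in any even dimension larger than two.

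\begin{remark}
Theorem~\ref{thm:main} does not cover $\Z^4$ or $q=1$. The conjecture of \cite{DS1} also predicts that $\log\phi_p^0[V_\gamma]/{\rm Per}(\gamma)$ converges for $p>\psd$, which we do not prove.
\end{remark}

Everything follows from a description of the free measure at $\psd$. Two cells of $E$ are \emph{neighbours} if they contain a common $(k-1)$-cell (a \emph{face}) or lie in a common $(k+1)$-cell (a \emph{coface}). Distances and clusters refer to this graph. The \emph{core} of $\omega$ is the union of the supports of the finite cycles contained in $\omega$.

\begin{theorem}\label{thm:free}
For every $q_0>1$ there exist $k_0$ and $c_1>0$ such that for $k\ge k_0$, $q\ge q_0$, $e\in E$ and $\rho\ge0$,
\begin{equation}\label{eq:tail}
\phi^0_{\psd}[\text{$e$ is connected in the core to distance $\rho$}]\le q^{-c_1k(\rho+1)}.
\end{equation}
Moreover, $\phi^0_{\psd}[V_\gamma]\le q^{-c_1{\rm Area}(\gamma)/k^2}$ when all the sides of $\Sigma$ are large enough.
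\end{theorem}

For $\rho=0$, the event in \eqref{eq:tail} is that $e$ belongs to the core. The proof rests on three propositions. The first concerns independent percolation. Let $\theta(u)$ be the probability that a given cell is spanned by a Bernoulli subset of $E$ of density $u$.

\begin{proposition}[Sharp threshold for independent cells]\label{prop:1}
For every $\delta>0$ there is $c>0$ such that for $k$ large enough,
$$\theta(\tfrac12-\delta)\le\exp(-k^c)\qquad\text{and}\qquad\theta(\tfrac12+\delta)\ge1-\exp(-k^c).$$
\end{proposition}

To state the other two, set $x:=1-\psd=1/(1+\sqrt q)$ and
$$n(T):=|T|-r(T),\qquad \tau(T):=r(T)-\tfrac12|T|,\qquad D_W(\xi):=\tfrac12|W|+|\xi\setminus W|-r(\xi).$$
We shall see that $\tau(T)$ controls the size of the boundary of $T$. Let $\P_x$ be the Bernoulli law of density $x$. At $\psd$, the weight of $\omega$ is proportional to $\P_x(\omega)q^{n(\omega)}$. Since $1-x=\sqrt q\,x$, we have for every $W\subset\Lambda$
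\begin{equation}\label{eq:flip}
\P_x(\omega)\,q^{n(\omega)}=\P_x(\omega\sd W)\,q^{D_W(\omega)} .
\end{equation}
Thus $D_W$ compares the model with the product measure that has density $1-x$ on the shape $W$ and density $x$ elsewhere.

Fix a $(k-1)$-chain $\gamma$, possibly zero. We always have $r(T)+|\xi\setminus T|\ge r(T\cup\xi)\ge r(\xi)$. Call $T$ a \emph{hull} of $\xi$ if
$$r(T)+|\xi\setminus T|=r(\xi)\qquad\text{and}\qquad\gamma\in\langle T\rangle .$$
In that case $\langle T\rangle\subset\langle\xi\rangle$, and the boundaries of the cells of $\xi\setminus T$ are independent modulo $\langle T\rangle$. In particular, $T$ contains the support of every chain in $\xi$ whose boundary is a multiple of $\gamma$.

For disjoint finite sets $I,A\subset E$, let $[I,A]:=\{T:I\subset T\subset I\cup A\}$. If $\xi\in[I,A]$ and $\gamma\in\langle\xi\rangle$, let $t(\xi)$ be the minimum of $\tau$ over the hulls of $\xi$ that belong to $[I,A]$. In the next two propositions, we assume that
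\begin{equation}\label{eq:size}
t\ge\sqrt k\qquad\text{and}\qquad|A|\le k^{200}\,t .
\end{equation}

\begin{proposition}[Cost of a fixed shape]\label{prop:2}
For every $q_0>1$ there are $\varepsilon_0,c_0>0$ such that the following holds for $k$ large enough and all $q\ge q_0$. Let $W\in[I,A]$ and $\xi=W\sd b$, where $b$ is a Bernoulli subset of $A$ of density $x$. Then
$$\E\big[q^{D_W(\xi)}\,;\ t(\xi)=t,\ D_W(\xi)\le\varepsilon_0t\big]\le q^{-c_0t}.$$
\end{proposition}

\begin{proposition}[Few shapes suffice]\label{prop:3}
For every $\varepsilon>0$ and $k$ large enough, there is a family $\mathcal W\subset[I,A]$ of at most $e^{\varepsilon t}$ sets with the following property. For every $\xi\in[I,A]$ with $t(\xi)=t$, some $W\in\mathcal W$ satisfies $D_W(\xi)\le\varepsilon t$.
\end{proposition}

Proposition~\ref{prop:2} supplies the energy and Proposition~\ref{prop:3} the entropy bound of a Peierls argument. The entropy is negligible for large $k$, which is why $q$ may be close to $1$.

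\paragraph{Notation} We identify a cell of any dimension with twice its centre. This is a point of $\Z^d$, and the dimension of the cell is its number of odd coordinates. The graph distance on $E$ is half the $\ell^1$ distance. The set $N_\rho(Y)$ of cells within distance $\rho$ of $Y$ has at most $(5k^2)^\rho|Y|$ elements. A pair of neighbours is \emph{mixed} for $T$ if exactly one of them is in $T$.

A \emph{cocycle} is a function $E\to\F$ that vanishes on the boundary of every coface. Equivalently, it has the form $e\mapsto a(\partial e)$ for a function $a$ on faces. If the cocycle is supported in a box, $a$ can be supported in this box enlarged by one lattice unit. The duality $e\mapsto e^*:=e+(1,\dots,1)$ preserves distances and, up to orientations, exchanges cycles and cocycles. Hence the cocycles supported in $Y$ form a space of dimension $n(Y^*)$.

We use the FKG inequality, the finite energy property and the stochastic monotonicity of $\phi^0_{\Lambda,p}$ in $\Lambda$ and $p$. They follow from the submodularity of $r$; see \cite{HS,DS1}. Unless stated otherwise, constants $c,C$ do not depend on $k$ or $\F$, and depend on $q$ only through $q_0$.

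\paragraph{Organization} Sections~\ref{sec:1}--\ref{sec:3} prove the three propositions. Section~\ref{sec:free} constructs the contours and proves Theorem~\ref{thm:free}, and Section~\ref{sec:main} deduces Theorem~\ref{thm:main}. The origins of the arguments are discussed after the proofs.

\section{Proof of Proposition~\ref{prop:1}}\label{sec:1}

We first bound the rank from below by a local quantity. Fix integers $m\le d$ and $\ell\ge1$. Choose a set $J$ of $m$ coordinates uniformly at random. For each $i\in J$, cut $\Z$ into consecutive intervals of the form $\{2a+1,\dots,2a+2\ell\}$, with an independent uniform shift. A \emph{block} is a set of cells, of all dimensions, obtained by fixing the coordinates outside $J$ and an interval for each coordinate in $J$. A \emph{window} is the set of $k$-cells of a block. Its cells all have the same number $j$ of odd coordinates in $J$. For the window containing a given cell, $j$ is hypergeometric with mean $m/2$.

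In a window $w$, keep only the terms of $\partial e$ that lie in the block of $e$. Let $r_w$ be the rank function of this truncated operator. Spanning \emph{in the window} also refers to this operator. Define the height of a block as the number of odd coordinates outside $J$ plus the sum of the indices of its intervals. The discarded terms lie in blocks of smaller height. So $\partial$ is block triangular, and
\begin{equation}\label{eq:windows}
r(T)\ge\sum_w r_w(T\cap w).
\end{equation}
The complex of a block is a tensor product of $m$ acyclic complexes, with $\binom mj\ell^m$ cells in degree $j$. It is therefore acyclic, which gives
\begin{equation}\label{eq:rate}
r_w(w)=\tbinom{m-1}{j-1}\ell^m=\tfrac jm|w| .
\end{equation}
Up to boundary terms, this also shows that the rank per $j$-cell of a large box of $\Z^m$ is $j/m$.

\begin{lemma}\label{lem:mixed}
A finite set $T$ has at most $80k^2\tau(T)$ mixed pairs. In particular $\tau(T)\ge0$.
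\end{lemma}

\begin{proof}
Take $m=2$ and $\ell=1$. Then $r_w(T\cap w)-\frac j2|T\cap w|$ equals $\frac12$ if $w$ is a mixed pair, and $0$ otherwise. Average \eqref{eq:windows} over $J$ and over the reflections of its two coordinates. Every pair of neighbours differing in two coordinates is a window for one of these $4\binom d2\le8k^2$ choices. So at most $16k^2\tau(T)$ such pairs are mixed. A mixed pair differing in one coordinate lies in a triangle with one of them, and each of them lies in at most four such triangles.
\end{proof}

Give the cells independent uniform labels $U_e\in[0,1]$, and set $\omega_u:=\{e:U_e<u\}$.

\begin{lemma}\label{lem:window}
For every $\delta\in(0,\frac14)$ there is $c\in(0,\frac12)$ such that for $m$ large enough, there is $\ell=\ell(m,\delta)$ with the following property. Fix $e$ and $J$ such that $|j-m/2|\le\delta m/2$. With probability at least $1-m^{-c}$ over the shifts and the labels, $e$ is spanned in its window by $\omega_{1/2+\delta}$ but not by $\omega_{1/2-\delta}$.
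\end{lemma}

By Hoeffding's inequality, the condition on $J$ fails with probability at most $2e^{-\delta^2m/2}$.

\begin{proof}
Consider the $j$-cells of $\Z^m$. Let $h(u)$ be the probability that $e$ is spanned by the cells of $\omega_u$ in a cube of radius $L$ centred at $e$. Talagrand's inequality \cite[Corollary~1.2]{Tal} gives
$$h'\ge c\,h(1-h)\log(1/\iota),$$
where $c$ is universal and $\iota$ is the largest probability that a cell is pivotal. The symmetries fixing $e$ have orbits of size at least $\min(j,m-j)\ge m/3$ on the other cells. So $h'\ge m\iota/3$ by Russo's formula. Comparing $\iota$ with $m^{-1/2}$, we obtain $h'\ge c\,h(1-h)\log m$.

Add the cells of a box of side $L$ in the order of their labels. The number of cells that are spanned when they arrive is the dimension of the cycle space of the box. Hence $\int_0^1h\ge1-j/m-\delta/8$ for $L=L(m,\delta)$ large. This forces $h(j/m+\delta/4)\ge\delta/8$, and then
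$$h(\tfrac12+\delta)\ge h(j/m+\delta/2)\ge1-(8/\delta)\,m^{-c\delta/4}.$$
Apply this also to the $(m-j)$-cells of the dual lattice. With the same probability bound, there is a cocycle supported in the cube which vanishes on $\omega_{1/2-\delta}\setminus\{e\}$ but not at $e$. It has the form $a\circ\partial$, with $a$ supported in the enlarged cube. For $\ell$ large, this enlarged cube lies in the interior of the block of $e$ with probability at least $1-1/m$, and then both conclusions hold in the window.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:1}]
Adding the cells in the order of their labels shows that, along boxes $\Lambda\uparrow E$,
\begin{equation}\label{eq:area}
\frac{\E[n(\omega_u\cap\Lambda)]}{|\Lambda|}\longrightarrow\nu(u):=\int_0^u\theta,\qquad\text{and}\qquad\nu(1)=\tfrac12 .
\end{equation}
Let $u\le\frac12-\delta$ and $m=\lfloor\sqrt k\rfloor$, and take $c,\ell$ from Lemma~\ref{lem:window}. Let $a_e$ be the proportion of choices of $J$ and of the shifts for which $\omega_u$ spans $e$ in its window. By \eqref{eq:windows},
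\begin{equation}\label{eq:ae}
n(S)\le\sum_{e\in S}a_e\qquad\text{for every finite }S\subset\omega_u .
\end{equation}

We claim that $\P[a_e>4m^{-c}]\le e^{-\sqrt m}$. Let $Y_J$ be the proportion of shifts for which $e$ is spanned if $J$ satisfies the condition of Lemma~\ref{lem:window}, and let $Y_J=0$ otherwise. Let $\bar Y$ be the average of the $Y_J$, so that $a_e\le\bar Y+m^{-c}$. Variables $Y_J$ with disjoint sets $J$ are independent, because their windows meet only at $e$. Now $m\bar Y$ is an average of sums of $m$ such variables. Jensen's inequality gives $\E[e^{m\bar Y}]\le(1+2m^{-c})^m$, and the claim follows from Markov's inequality.

Apply \eqref{eq:ae} to the core of $\omega_u\cap\Lambda$, whose expected size is at most $\theta(u)|\Lambda|$. We get
$$\nu(u)\le4m^{-c}\,\theta(u)+e^{-\sqrt m}\qquad\text{for }u\le\tfrac12-\delta .$$
Since $\nu'=\theta$ almost everywhere, integration gives
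$$\delta\,\theta(\tfrac12-3\delta)\le\nu(\tfrac12-2\delta)\le e^{-\sqrt m}+e^{-\delta m^c/4}.$$
As $\delta$ is arbitrary, this proves the first inequality.

The supports of a finite cycle and of a cocycle cannot meet in exactly one cell. By duality, $\theta(u)+\theta(1-u)\le1$. By \eqref{eq:area}, equality holds for almost every $u$. The second inequality follows from the first and from the monotonicity of $\theta$.
\end{proof}

\comments
\cm1 In \cite{BD,DRT}, a sharp threshold theorem is applied to crossings in the random-cluster measure. Here it is applied only to product measures, and a dimension count locates the threshold. This part of Lemma~\ref{lem:window} follows the proof that Reed--Muller codes achieve capacity on erasure channels \cite{KKM}.
\cm2 Talagrand's inequality gives only a small power of $k$, while we need to beat $k^{200}$. Boosting a weak estimate through nearly disjoint subsystems is in the spirit of \cite{AS}.

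\section{Proof of Proposition~\ref{prop:2}}\label{sec:2}

Write $D(b):=D_W(W\sd b)$. Adding a cell to $b$ increases $D$ by $0$ or $1$. The next lemma reduces its exponential moments to expectations. Here $\E_y$ refers to a Bernoulli subset of $A$ of density $y$.

\begin{lemma}\label{lem:sam}
Let $F$ be a function of $b\subset A$ whose increments lie in $[0,1]$. Let $Q>1$, $\lambda\in(0,1)$ and $y=(Q^\lambda-1)/(Q-1)$. Then $\E_y[Q^F]\le Q^{\E_\lambda[F]}$.
\end{lemma}

\begin{proof}
By concavity, $1-y+yv\le v^\lambda$ for $v\in[1,Q]$. Let $M_0,M_1$ be the conditional expectations of $Q^F$ given that a fixed cell is absent or present. Then $M_1/M_0\in[1,Q]$, so $\E_y[Q^F]\le M_0^{1-\lambda}M_1^\lambda$. Conclude by induction on $|A|$.
\end{proof}

Set $Q=\sqrt q$ and $\lambda=\frac12-2\delta$, and define $y$ as in the lemma. If $\delta=0$, then $y=1/(1+q^{1/4})>x$. As $q\to\infty$, $x/y\sim q^{-1/4+\delta}$. We may therefore fix $\delta,a>0$, depending only on $q_0$, such that
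$$x/y\le q^{-a}\qquad\text{for all }q\ge q_0 .$$
Let $\eta=\exp(-k^c)$ be the bound given by Proposition~\ref{prop:1} for this $\delta$.

\begin{lemma}\label{lem:mean}
We have
$$\E_\lambda[D(b)]\le\eta|A|-\delta^2\tau(W),\qquad \E_\lambda[D(b\setminus W)]\le\eta|A|,\qquad\E_\lambda[D(b\cap W)]\le\eta|A| .$$
\end{lemma}

\begin{proof}
Let $B$ be the set of cells of $E$ that are not spanned by the cells with smaller labels. Their boundaries are linearly independent, so $r(T)\ge|T\cap B|$ for every $T$. By \eqref{eq:area}, $\P[e\in B]=\frac12$.

For $u,v\le\frac12-\delta$, let $b$ consist of the cells of $A\setminus W$ with $U_e<u$ and the cells of $A\cap W$ with $U_e>1-v$. Let $f(u,v):=\E[D(b)]$. Proposition~\ref{prop:1} gives $\P[U_e<u,\,e\notin B]\le\eta$ and $\P[U_e>1-v,\,e\in B]\le\eta$. Therefore
$$\E[r(W\sd b)]\ge\E|(W\sd b)\cap B|\ge\tfrac12|W|+\E|b\setminus W|-\eta|A| ,$$
that is, $f(u,v)\le\eta|A|$. This gives the last two bounds.

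Since $r$ is submodular, $D$ is supermodular in $b\setminus W$ and in $b\cap W$ separately. So $f$ is convex in each variable. Also $f(0,0)=-\tau(W)$. Interpolating between the four corners of $[0,\frac12-\delta]^2$ gives the first bound, as the origin receives weight at least $\delta^2$.
\end{proof}

We must also treat the case where $t(\xi)$ is much larger than $\tau(W)$. Define
\begin{align*}
n_1(b)&:=|b\setminus W|-\dim(\langle W\cup b\rangle+\F\gamma)+\dim(\langle W\rangle+\F\gamma),\\
n_2(b)&:=r(W)-r(W\setminus b).
\end{align*}
These functions are supermodular, with increments $0$ or $1$. They satisfy $n_1(b)\le D(b\setminus W)+\tau(W)+1$ and $n_2(b)=D(b\cap W)+\tau(W)$. By supermodularity, the sets
$$X_i(b):=\{e\in b:n_i(b\setminus\{e\})<n_i(b)\}$$
are increasing in $b$.

\begin{lemma}\label{lem:fragile}
If $\gamma\in\langle\xi\rangle$, then $t(\xi)\le\tau(W)+\frac12|X_1(b)|+\frac12|X_2(b)|$. Moreover, for $i=1,2$ and integers $s,v\ge0$,
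$$\P_x[|X_i|\ge s]\le\tbinom{s+v}{v}q^{-as}+Q^{\tau(W)+1+\eta|A|-v}.$$
\end{lemma}

\begin{proof}
Let $T=W\sd(X_1\cup X_2)$. The cells of $W\cap b$ outside $X_2$ are spanned by $W\setminus b$, so $r(T)=r(T\cap\xi)$. The cells of $\xi\setminus T$ lie in $b\setminus W$ but not in $X_1$. Hence they belong to no chain of $\xi$ with boundary in $\F\gamma$. It follows that $T$ is a hull of $\xi$. Changing one cell changes $\tau$ by $\pm\frac12$, which proves the first claim.

For the second, sample $b^+$ with density $y$, and obtain $b$ by keeping each cell with probability $x/y$. Start from the set $b^+$. As long as $X_i$ of the current set contains an unexamined cell, examine one, and delete it if it is not kept. Each deletion lowers $n_i$ by one. When the procedure stops, every cell of $X_i(b)$ has been examined and kept. So if $n_i(b^+)\le v$ and $|X_i(b)|\ge s$, then at least $s$ of the first $s+v$ examined cells were kept. This has probability at most $\binom{s+v}v(x/y)^s$. Finally, Lemmas~\ref{lem:sam} and~\ref{lem:mean} bound $\P_y[n_i>v]$ by the second term.
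\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:2}]
By \eqref{eq:size}, $1+\eta|A|=o(t)$ as $k\to\infty$. Choose $\alpha\in(0,1)$ such that $\binom{s+v}v\le q_0^{as/2}$ whenever $v\le\alpha s$.

\smallskip\noindent\textbf{Case 1: $\tau(W)\le\alpha t/4$.} If $t(\xi)=t$, then one of $X_1,X_2$ has at least $t/2$ cells. Apply Lemma~\ref{lem:fragile} with $s=\lceil t/2\rceil$ and $v=\lfloor\alpha t/2\rfloor$. The expectation in the proposition is at most
$$2q^{\varepsilon_0t}\big(q^{-at/4}+Q^{-\alpha t/4+o(t)}\big).$$

\noindent\textbf{Case 2: $\tau(W)>\alpha t/4$.} Let $\beta=\delta^2\alpha/8$. Since $x\le y$, Lemmas~\ref{lem:sam} and~\ref{lem:mean} give $\P_x[D\ge-\beta t]\le Q^{-\beta t+o(t)}$. The expectation is at most
$$q^{-\beta t}+q^{\varepsilon_0t}Q^{-\beta t+o(t)}.$$

In both cases the claim follows if $\varepsilon_0$ and $c_0$ are small enough.
\end{proof}

\comments
\cm1 Lemma~\ref{lem:sam} is an elementary relative of an inequality of Samorodnitsky \cite{Sam}. With $Q=q$ and $\lambda=\frac12$, it gives exactly $y=x$. It thus links the two self-dual points with nothing to spare. The restriction $D_W\le\varepsilon_0t$ is what allows us to use a smaller $Q$.
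\cm2 The identity $\P[e\in B]=\frac12$ is exact. For this reason the errors are proportional to $|A|$, and not to the volume of $W$.

\section{Proof of Proposition~\ref{prop:3}}\label{sec:3}

Let $T\in[I,A]$ be a hull of $\xi$ with $\tau(T)=t$. We construct $W$ in two steps. In each step the outcome is determined by $I$, $A$, $t$ and data taking $e^{o(t)}$ values as $k\to\infty$. The family $\mathcal W$ is the set of all possible outcomes. By \eqref{eq:size}, for fixed $c,C>0$, the number of subsets of $A$ with at most $Ck^{-c}t$ elements is
\begin{equation}\label{eq:binom}
\exp\big(O(tk^{-c}\log k)\big).
\end{equation}

\paragraph{Step 1: a rough approximation.} Let $P$ be the transition matrix of simple random walk on $E$. For fixed $i$, we have $P^i(e,f)\le C_ik^{-i}$. Indeed, along a path of length $i$ from $e$ to $f$, a coordinate where $e$ and $f$ agree is modified either never or at least twice. So there are at most $C_ik^i$ such paths, out of at least $k^{2i}$ starting at $e$.

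Let $h=P^{402}\one_T$. Lemma~\ref{lem:mixed} gives $\|h-\one_T\|_1\le402\|P\one_T-\one_T\|_1\le Ct$. Let $S$ contain each cell of $T\cap A$ independently with probability $k^{-201}$, and set $\hat h=P^{402}(\one_I+k^{201}\one_S)$. Then
$$\E|S|\le t/k\qquad\text{and}\qquad\E\|\hat h-h\|_2^2\le k^{201}|A|\cdot Ck^{-402}\le t .$$
Fix $S$ with $|S|\le3t/k$ and $\|\hat h-h\|_2^2\le3t$. The set $W_0:=I\cup\{e\in A:\hat h(e)>\frac12\}$ is determined by $S$, and
$$|W_0\sd T|\le s:=C_0t$$
for an absolute constant $C_0\ge1$.

Let $X:=(W_0\sd T)\cap(W_0\sd\xi)$, so that $|X|\le s$. The set $T':=W_0\sd X$ lies between $T\cap\xi$ and $T\cup\xi$. Thus $r(T')+|\xi\setminus T'|\le r(T)+|\xi\setminus T|=r(\xi)$, and equality holds. Substituting this in the definition of $D$ gives $D_{W_0}(\xi)=\frac12|X|-\tau(W_0\sd X)$. Since $X\subset W_0\sd\xi$, for every $V\subset A$ we have
\begin{equation}\label{eq:improve}
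D_{W_0\sd V}(\xi)\le\tfrac12|X|-\tau(W_0\sd X)-\sum_{e\in V}\big(\one_X(e)-\tfrac12\big).
\end{equation}
It remains to find a set $V$ with a short description that makes the right-hand side small.

\paragraph{Step 2: a product approximation of $X$.} Let $\delta=\varepsilon/(28C_0)$, which we may assume small. Fix $m,\ell$ so that the conclusion of Lemma~\ref{lem:window} holds with probability at least $1-\delta$, now including the choice of $J$. Windows have at most $M:=(2\ell)^m$ cells. In the rest of this section, constants may depend on $M$.

For $g\in[0,1]^A$, let $T_g$ be obtained from $W_0$ by flipping each $e\in A$ independently with probability $g_e$. Define
$$\Theta(g):=\tfrac12\|g\|_1-\E\Big[\sum_wr_w(T_g\cap w)-\tfrac12|T_g|\Big],$$
where the expectation includes the windows. By \eqref{eq:windows},
\begin{equation}\label{eq:thetaX}
\tfrac12|X|-\tau(W_0\sd X)\le\Theta(\one_X).
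\end{equation}

\begin{lemma}\label{lem:product}
$\Theta(g)\le\sum_e(g_e-\frac12)_++5\delta\|g\|_1$.
\end{lemma}

\begin{proof}
Let $B$ now be the set of cells that are not spanned in their window by cells with smaller labels. Given $j$, the position of $e$ in its window is uniform, up to a permutation of $J$. So \eqref{eq:rate} gives $\P[e\in B]=\E[j/m]=\frac12$. Extend $g$ by zero outside $A$. Flip $e\notin W_0$ when $U_e<g_e$, and flip $e\in W_0$ when $U_e>1-g_e$. The expectation in the definition of $\Theta$ is at least $\sum_e\E[\one_{T_g}(e)(\one_B(e)-\frac12)]$. The term of index $e$ equals
$$\P[U_e<g_e,\,e\in B]-\tfrac12g_e\ \text{ if }e\notin W_0,\qquad\P[U_e>1-g_e,\,e\notin B]-\tfrac12g_e\ \text{ if }e\in W_0 .$$
The event in Lemma~\ref{lem:window} is independent of $U_e$. So both probabilities are at least $(1-\delta)\min(g_e,\frac12-\delta)\ge\min(g_e,\frac12)-5\delta g_e$.
\end{proof}

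The function $\Theta$ is a multilinear polynomial $\sum_Yc_Y\prod_{e\in Y}g_e$. For $Y\ne\emptyset$, we have $|c_Y|\le C\,\P[Y\text{ lies in one window}]$. Two given cells lie in the same window with probability at most $m/d$. Hence there is $K=K(M)\ge1$ such that for $e\ne f$,
\begin{equation}\label{eq:coeff}
\sum_{Y\ni e}|c_Y|\le K,\qquad\sum_{Y\ni e,f}|c_Y|\le K/k .
\end{equation}
Set $\Psi(h,g):=K^{-1}\int_0^1\nabla\Theta(uh+(1-u)g)\,du$. Then $\|\Psi(\one_X,g)\|_\infty\le1$, and
\begin{equation}\label{eq:ftc}
\Theta(\one_X)-\Theta(g)=K\,(\one_X-g)\cdot\Psi(\one_X,g).
\end{equation}
This vector can be estimated from a small sample of $X$. Let $\sigma=k^{-1/(4M)}$. For $S\subset A$, let $\psi_{S,g}$ be $\Psi(\sigma^{-1}\one_S,g)$ with its entries truncated to $[-1,1]$.

\begin{lemma}\label{lem:sample}
Fix $\kappa>0$ and let $k$ be large. If $\|g\|_1\le3s$, there is $S\subset X$ with $|S|\le3\sigma s$ and $|(\one_X-g)\cdot(\psi_{S,g}-\Psi(\one_X,g))|\le\kappa s$.
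\end{lemma}

\begin{proof}
Put each cell of $X$ in $S$ independently with probability $\sigma$. By multilinearity, $\Psi(\sigma^{-1}\one_S,g)(e)$ has mean $\Psi(\one_X,g)(e)$. It is a sum over $Y\ni e$ of terms bounded by $|c_Y|\sigma^{-M}$. Two terms are independent unless their sets share a cell other than $e$. By \eqref{eq:coeff}, the variance is at most $C\sigma^{-2M}/k=Ck^{-1/2}$. Truncation does not increase the error, and $\|\one_X-g\|_1\le4s$. Markov's inequality concludes the proof.
\end{proof}

Let $\kappa=\delta/K$. We build $g$ by successive corrections, starting from $g\equiv k^{-200}$. A \emph{correction by} $\psi\in[-1,1]^A$ adds $\kappa\psi_e$ to $\log\frac{g_e}{1-g_e}$ for each $e$. The rule is as follows.
\begin{itemize}
\item If $\|g\|_1>3s$, correct by $\psi\equiv-1$.
\item Otherwise, consider $\psi=-\one_{\{g>1/2\}}$ and all $\psi=\psi_{S,g}$ with $|S|\le3\sigma s$. If one of them satisfies $(\one_X-g)\cdot\psi\ge6\kappa s$, correct by it. If none does, stop.
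\end{itemize}
The nonnegative quantity $-\sum_{e\in X}\log g_e-\sum_{e\in A\setminus X}\log(1-g_e)$ is initially at most $Cs\log k$. By Taylor's formula, a correction changes it by at most
$$-\kappa\,(\one_X-g)\cdot\psi+\kappa^2\|g\|_1\le-3\kappa^2s .$$
So there are at most $C\log k$ corrections. Each is described by its type and a set $S$. By \eqref{eq:binom} and $t\ge\sqrt k$, the final $g$ takes $e^{o(t)}$ values for each $W_0$.

Let $V=\{g>\frac12\}$ for the final $g$. The stopping rule, Lemma~\ref{lem:sample} and \eqref{eq:ftc} give
$$\|g\|_1\le3s,\qquad\Theta(\one_X)\le\Theta(g)+7\delta s,\qquad\sum_{e\in V}\big(\one_X(e)-\tfrac12\big)\ge\sum_e(g_e-\tfrac12)_+-6\delta s .$$
Together with \eqref{eq:improve}, \eqref{eq:thetaX} and Lemma~\ref{lem:product}, this yields $D_{W_0\sd V}(\xi)\le28\delta s=\varepsilon t$. \qed

\comments
\cm1 Approximating high-dimensional contours by members of a small family is an idea of Sapozhenko \cite{Sap} and of Lebowitz and Mazel \cite{LM}. Step~1 is of this type.
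\cm2 Step~2 uses the boosting proof of regularity lemmas \cite{TTV}. The role of a gradient with a short description is the same as in nonlinear large deviations \cite{CD}.

\section{Proof of Theorem~\ref{thm:free}}\label{sec:free}

In this section $p=\psd$. Write $\phi_Y:=\phi^0_{Y,\psd}$ and $\cZ_Y:=\E_x[q^{n(\omega\cap Y)}]$. Let $\Lambda=\Lambda_N$ be the set of $k$-cells of a cube of side $N$. We prove \eqref{eq:tail} for $\phi_{\Lambda_N}$ by induction on $N$, the case $N=0$ being empty. The area law will follow from the same estimate. We treat two situations together, each with a set $\Gamma$ of cells.
\begin{itemize}
\item[(a)] $\gamma=0$, $\Gamma=\{e\}$, and $e$ is in the core of $\omega$. Set $z=0$.
\item[(b)] $\gamma=\partial\Sigma$, $\Gamma$ is the set of cells having a face in $\gamma$, and $V_\gamma$ occurs. Choose a chain $z$ in $\omega$ with $\partial z=\gamma$, all of whose clusters meet $\Gamma$.
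\end{itemize}
Let $Z$ be a hull of $\omega$ with minimal $\tau$. It contains the core and the support of $z$. It is contained in $\Lambda$, since $\langle Z\rangle\subset\langle\omega\rangle$.

\begin{lemma}\label{lem:growth}
Let $\{f,f'\}$ be a mixed pair of $Z$. In situation (b), assume that $f,f'\notin\Gamma$. Then $N_4(\{f\})$ contains at least $ck^3$ mixed pairs of $Z$.
\end{lemma}

\begin{proof}
No coface has exactly one cell outside $Z$, and no face outside $\gamma$ lies in exactly one cell of $Z$. Otherwise, adding or removing that cell would give a hull with smaller $\tau$.

Call a cell \emph{heavy} if it belongs to at least $k^2/4$ mixed pairs. Suppose that neither cell of a mixed pair $\{g,g'\}$ is heavy. There are at least $(k-1)^2$ ways to choose an odd and an even coordinate on which $g$ and $g'$ agree. Adding $1$ to both coordinates translates the pair to another pair of neighbours. At least $(k-1)^2-k^2/2$ of these translates are mixed. They lie on distinct translates of a face or coface shared by $g$ and $g'$, and each such face or coface carries at least $2k$ mixed pairs. This gives $ck^3$ mixed pairs in $N_2(\{g\})$.

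We may therefore assume that every mixed pair in $N_2(\{f\})$ contains a heavy cell. Let $h\in\{f,f'\}$ be heavy. If $h\in Z$, at least $k/10$ of its faces lie in a cell outside $Z$. Each of these faces lies in a second cell of $Z$. So it carries a mixed pair avoiding $h$, and hence a heavy cell other than $h$. Distinct faces give distinct cells. We obtain $k/10$ heavy cells, and thus $k^3/80$ mixed pairs. If $h\notin Z$, use cofaces instead.
\end{proof}

\paragraph{The contour.} Every closed path in $E$ is a sum of triangles modulo $2$. To see this, assign to a generic point of $\mathbb R^d$ the cell obtained by rounding the $k$ coordinates closest to odd integers to odd integers, and the others to even integers. This tiles $\mathbb R^d$ by convex polytopes. Facets separate neighbours that differ in two coordinates, and three tiles meet around each face of codimension two. The claim follows because $\mathbb R^d$ is simply connected and every other pair of neighbours completes a triangle.

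Link two mixed pairs of $Z$ if they are within distance $100$, and call the resulting connected components \emph{classes}. A class $\mathsf c$ contains an even number of edges of each triangle. So it is the set of mixed pairs of a finite set ${\rm int}(\mathsf c)$. This set lies in $\Lambda$ and in the smallest box ${\rm box}(\mathsf c)$ containing the class. The set $Z$ is the symmetric difference of all the sets ${\rm int}(\mathsf c)$.

\emph{Keep} a class if its box is within $\ell^1$ distance $200$ of $\Gamma$. Let $T_0$ be the symmetric difference of the interiors of the kept classes, and set $t:=\tau(T_0)$. Then
\begin{equation}\label{eq:agree}
\text{$Z$ and $T_0$ agree within distance $100$ of $\Gamma$ and of the kept classes.}
\end{equation}
Indeed, if ${\rm int}(\mathsf c)$ meets $N_{100}(\Gamma)$, then $\mathsf c$ is kept. If it comes within distance $100$ of a kept class $\mathsf c'\ne\mathsf c$, then it contains all of $\mathsf c'$, and again $\mathsf c$ is kept.

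Mixed pairs of $T_0$ are mixed pairs of $Z$. So $T_0$ contains every cluster of $Z$ meeting $\Gamma$, and in particular the support of $z$. In situation (a), Lemmas~\ref{lem:mixed} and~\ref{lem:growth} give $t\ge c_2k$ for an absolute constant $c_2$. We shall prove, in both situations, that
\begin{equation}\label{eq:peierls}
\phi_\Lambda[\tau(T_0)=t]\le q^{-c_0t/2}\qquad\text{for all }t\ge c_2k|\Gamma| .
\end{equation}

\paragraph{Entropy of the location.} Fix such a $t$. Starting from $\Gamma$, add cells of mixed pairs of $T_0$ one at a time, each at distance more than $10$ from the current set, until this is no longer possible. Call the result $\cN$. By Lemmas~\ref{lem:mixed} and~\ref{lem:growth}, $|\cN|\le Ct/k$. Set
$$A:=N_{100}(\cN)\cap\Lambda,\qquad I:=T_0\setminus A,\qquad O:=\Lambda\setminus(A\cup I).$$
Then \eqref{eq:size} holds, and $Z\cap A=T_0\cap A$ by \eqref{eq:agree}. No cell of $I\cup O$ belongs to a mixed pair of $T_0$.

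\begin{lemma}\label{lem:count}
The pair $(I,A)$ takes at most $k^{Ct/k}$ values. Every cluster of $T_0$ has diameter at most $Ct/k$.
\end{lemma}

\begin{proof}
Split $\cN$ into groups by joining cells at distance at most $130$. Each kept class lies within distance $10$ of a single group. The box of a group of $i$ cells has $\ell^1$ diameter at most $Ci$. A cluster of $T_0$ lies in the interior of a kept class, which proves the second claim.

The box of each group is within bounded distance of $\Gamma$. So $\cN$ is contained in a set of at most $Ct/k$ cells, all of whose clusters meet $\Gamma$. This leaves $k^{Ct/k}$ choices for $\cN$.

Given $\cN$, the indicator of $T_0$ is constant on each cluster $K$ of $E\setminus N_{10}(\cN)$, and zero if $K$ is infinite. To determine $I$, we only need its value on the finite clusters not contained in $N_{100}(\cN)$. Such a cluster contains a ball of radius $90$, so $|K|\ge\binom k{90}$. A point is determined by the two lines through it in the first two directions. Hence $K$ meets at least $|K|^{1/2}$ parallel lines, and has at least $|K|^{1/2}$ cells in $N_{11}(\cN)$. As $|N_{11}(\cN)|\le(5k^2)^{11}|\cN|$, there are at most $|\cN|$ such clusters.
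\end{proof}

\paragraph{Cutting out the contour.} Let $\xi:=(\omega\cap A)\cup I\in[I,A]$.

\begin{lemma}\label{lem:cut}
We have $t(\xi)=t$ and $r(\omega)\ge r(\xi)-n((I\setminus\omega)^*)+r(\omega\cap O)$.
\end{lemma}

\begin{proof}
Let $H=I\setminus Z$. For $T\in[I,A]$, let $\hat T=(T\setminus H)\cup(Z\cap O)$, so that $\hat T_0=Z$. We claim that
\begin{equation}\label{eq:hat}
r(\hat T)\le r(T)-n(H^*)+r(Z\cap O),\qquad\text{with equality for }T=T_0 .
\end{equation}
The difference $r(T)-r(T\setminus H)$ is the dimension of the space of restrictions to $H$ of cocycles vanishing on $T\setminus H$. It is therefore at least $n(H^*)$, which gives the inequality. Every coface containing a cell of $H$ has all its cells in $T_0$. So for $T=T_0$, each such restriction, extended by zero, is a cocycle. Also, no cell of $Z\cap O$ has a neighbour in $T_0$. This gives the equality.

The differences $|\omega\setminus\hat T|-|\xi\setminus T|$ and $|\hat T|-|T|$ do not depend on $T$. So \eqref{eq:hat} implies
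$$\big(r(T)+|\xi\setminus T|\big)-\big(r(T_0)+|\xi\setminus T_0|\big)\ge r(\hat T)+|\omega\setminus\hat T|-r(\omega)\ge0$$
and $\tau(T)-\tau(T_0)\ge\tau(\hat T)-\tau(Z)$. Taking $T=\xi$ shows that $T_0$ is a hull of $\xi$. Any other hull $T\in[I,A]$ of $\xi$ contains the support of $z$, and so does $\hat T$. By the last display, $\hat T$ is then a hull of $\omega$. The minimality of $Z$ gives $\tau(T)\ge\tau(T_0)$. Hence $t(\xi)=t$.

Finally, the equality in \eqref{eq:hat} gives
$$r(\omega)=r(Z)+|\omega\setminus Z|=r(\xi)-\big(n(H^*)-|\omega\cap H|\big)+\big(r(Z\cap O)+|\omega\cap O\setminus Z|\big).$$
The first bracket is at most $n((I\setminus\omega)^*)$, and the second is at least $r(\omega\cap O)$.
\end{proof}

Fix $\varepsilon\le\varepsilon_0$ with $e^\varepsilon\le q_0^{c_0/4}$. Proposition~\ref{prop:3} provides $W\in\mathcal W$ with $D_W(\xi)\le\varepsilon t$. By Lemma~\ref{lem:cut},
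$$D_W(\omega)\le D_W(\xi)+n((I\setminus\omega)^*)+n(\omega\cap O).$$
The three terms depend on the restrictions of $\omega\sd W$ to $A$, $I$ and $O$ respectively. Sum \eqref{eq:flip} over the configurations with given $(I,A,W)$, and apply Proposition~\ref{prop:2}. Since $\cZ_\Lambda\ge\cZ_I\cZ_O$, these configurations have total probability at most
\begin{equation}\label{eq:one}
q^{-c_0t}\,\frac{\cZ_{I^*}\cZ_O}{\cZ_\Lambda}\le q^{-c_0t}\,\frac{\cZ_{I^*}}{\cZ_I}.
\end{equation}

\paragraph{The volume terms cancel.} All the neighbours of cells of $I$ are in $\Lambda_N$, so $I^*$ lies in a translate of $\Lambda_{N-1}$. By the induction hypothesis and monotonicity, \eqref{eq:tail} holds for $\phi_Y$ whenever $Y\subset I^*$.

\begin{lemma}\label{lem:ratio}
For $k$ large enough in terms of $q_0$ and $c_1$, we have $\log(\cZ_{I^*}/\cZ_I)\le|A|\,q^{-c_1k/2}$.
\end{lemma}

\begin{proof}
For $f\in Y$, let
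$$G(Y,f):=\log(\cZ_Y/\cZ_{Y\setminus\{f\}})=\log(1-x)-\log\phi_Y[f\notin\omega].$$
This is increasing in $Y$. Let $Y\subset I^*$, $\rho\ge1$ and $\mathsf B=N_{\rho-1}(\{f\})$. Let $K$ be the union of the clusters of the core that are not contained in $\mathsf B$, and let $Y'=Y\cap\mathsf B\setminus N_1(K)$. Condition on $K$ and on $\omega\setminus Y'$. Then $n(\omega)=n(K)+n(\omega\cap Y')$. So $\omega\cap Y'$ has law $\phi_{Y'}$ conditioned on the decreasing event that the core of $\omega$ lies in $K\cup Y'$. By FKG and \eqref{eq:tail},
$$\phi_Y[f\in\omega]-\phi_{Y\cap\mathsf B}[f\in\omega]\le\phi_Y[f\in N_1(K)]\le5k^2q^{-c_1k\rho}.$$
As $\phi_Y[f\notin\omega]\ge x$, we deduce that $G(Y,f)\le G(Y\cap\mathsf B,f)+5k^2x^{-1}q^{-c_1k\rho}$.

Add the cells of $I$ in a uniformly random order, and write $\log\cZ_I$ as the sum over $f\in I$ of the expected increment caused by $f$. Do the same for $I^*$. Suppose that $f$ is at distance $\rho$ from $E\setminus I$. Then $f^*$ is at distance $\rho$ from $E\setminus I^*$. The expected increments computed in the balls of radius $\rho-1$ around $f$ and $f^*$ are equal, because lattice symmetries act transitively on $E$. So the contribution of $f^*$ exceeds that of $f$ by at most $5k^2x^{-1}q^{-c_1k\rho}$. There are at most $(5k^2)^\rho|A|$ such cells $f$. Summing over $\rho\ge1$ concludes the proof.
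\end{proof}

We now sum \eqref{eq:one} over $(I,A,W)$. Lemmas~\ref{lem:count} and~\ref{lem:ratio} contribute a factor $e^{o(t)}$, and the choice of $W$ a factor $e^{\varepsilon t}\le q^{c_0t/4}$. This proves \eqref{eq:peierls} for $k$ large.

In situation (a), suppose that $e$ is connected in the core to distance $\rho$. Then $t\ge ck(\rho+1)$, by Lemma~\ref{lem:count} and $t\ge c_2k$. Summing \eqref{eq:peierls} over half-integers $t$ gives \eqref{eq:tail} for $\phi_{\Lambda_N}$, provided $c_1$ was chosen as a small absolute multiple of $c_0$. This completes the induction.

In situation (b), the projection of $z$ on the plane of $\Sigma$ has boundary $\gamma$, so it equals $\Sigma$. Hence $T_0$ meets at least ${\rm Area}(\gamma)$ lines in a fixed direction orthogonal to $\Sigma$, and each of them contains a mixed pair. By Lemma~\ref{lem:mixed}, $t\ge{\rm Area}(\gamma)/(80k^2)$. This exceeds $c_2k|\Gamma|$ when the sides of $\Sigma$ are large, and \eqref{eq:peierls} gives the area law for $\phi_{\Lambda_N}$.

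Both events are increasing unions of local events, so the bounds pass to the limit $N\to\infty$. \qed

\comments
\cm1 The induction on the volume is the usual way of proving that contours are stable in Pirogov--Sinai theory; see \cite{Zah}. In \cite{LMR}, the Peierls estimate comes from taking $q$ large.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The first assertion follows from Theorem~\ref{thm:free} and monotonicity in $p$.

The wired measure $\phi^1_p$ is the limit of the measures under which all cells outside $\Lambda$ are open, and the set $\zeta\subset\Lambda$ of closed cells has weight $(1-p)^{|\zeta|}p^{|\Lambda\setminus\zeta|}q^{n(\zeta^*)}$. Under $\phi^1_{\psd}$, the set $\zeta^*$ therefore has law $\phi^0_{\psd}$.

Say that $e$ is \emph{blocked} if some finitely supported cocycle vanishes on $\omega\setminus\{e\}$ but not at $e$. A cell cannot be both spanned and blocked. Let $\pi=p/(p+q(1-p))$. The one-cell conditional probabilities in finite volume give, by monotone limits,
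\begin{equation}\label{eq:density}
\phi^0_p[e\in\omega]=\pi+(p-\pi)\,\phi_p^0[e\text{ spanned}],\qquad\phi^1_p[e\in\omega]=\pi+(p-\pi)\,\phi_p^1[e\text{ not blocked}].
\end{equation}
Also $\phi_p^0[e\text{ is in the core}]=p\,\phi_p^0[e\text{ spanned}]$. At $\psd$ we have $\pi=x$, so \eqref{eq:tail} gives
$$1-\phi^1_{\psd}[e\in\omega]=\phi^0_{\psd}[e\in\omega]\le x+q^{-c_1k}<\tfrac12$$
for $k$ large. This is the third assertion.

For the second, let $V'_\gamma$ be the increasing event that every finitely supported cocycle vanishing on $\omega$ also vanishes on the chain $\Sigma$. Call \emph{dual core} the union of the supports of the finitely supported cocycles vanishing on $\omega$. Each of these cocycles is a sum of cocycles supported in single clusters of the dual core. If the enlarged box of a cluster avoids $\gamma$, its cocycles have the form $a\circ\partial$ with $a(\gamma)=0$.

Let $\rho_e$ be the integer part of the $\ell^1$ distance from $e$ to $\gamma$ divided by $4d$. By the previous paragraph, $V'_\gamma$ occurs if no cell $e$ is connected in the dual core to distance $\rho_e$. Duality, \eqref{eq:tail} and FKG give, for $p\ge\psd$,
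\begin{equation}\label{eq:per}
\phi^1_p[V'_\gamma]\ge\phi^1_{\psd}[V'_\gamma]\ge\prod_{e\in E}\big(1-q^{-c_1k(\rho_e+1)}\big)\ge e^{-C(k)\,{\rm Per}(\gamma)} .
\end{equation}

It remains to pass to the free measure. The free and wired weights in $\Lambda_N$ are proportional up to a factor $\exp(O(N^{d-1}))$. The convexity argument of \cite[Section~4.5]{Gri} thus shows that $\phi^0_p=\phi^1_p$ for all but countably many $p$. Fix such a $p>\psd$. By \eqref{eq:density}, almost surely every cell is spanned or blocked. By finite energy, this remains true after opening any finite set of cells.

Suppose that $V_\gamma$ fails. Choose cells $e_1,\dots,e_s$ of $\Sigma$ whose boundaries form a basis of $\langle\omega\cup\Sigma\rangle/\langle\omega\rangle$. Write $\gamma\equiv\sum_ia_i\,\partial e_i$ in this quotient, with, say, $a_1\ne0$. After opening $e_2,\dots,e_s$, the cell $e_1$ is not spanned, so it is blocked. A blocking cocycle with value $1$ at $e_1$ takes the value $a_1$ on $\Sigma$. So $V'_\gamma$ fails too.

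Hence $\phi_p^0[V_\gamma]\ge\phi^1_p[V'_\gamma]$, and \eqref{eq:per} gives the perimeter law at $p$. Monotonicity extends it to every $p>\psd$. \qed

\comments
\cm1 The measure $\phi^0_p$ lies stochastically between the Bernoulli measures of densities $\pi$ and $p$. Taking $q$ close to $1$, we see that for every $\delta>0$ and all large $k$, independent plaquette percolation has an area law below $\frac12-\delta$ and a perimeter law above $\frac12+\delta$. Our argument does not close this window.

\end{document}
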